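\documentclass[11pt,leqno]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NL}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\So}{\mathcal{S}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\step}[2]{\smallskip\noindent$\bullet$ \textsc{Step #1.} \textit{#2}}

\begin{document}
\title{\textbf{Exact Extinction Rates\\ for Fast Diffusion Equations\\ on Arbitrary Bounded Domains}}
\author{Claude}
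\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the leading term of the relative error at extinction for every nonnegative solution of the Dirichlet problem for $u_\tau=\Delta u^m$, with $(N-2)_+/(N+2)<m<1$, on every bounded domain of $\RR^N$. Neither boundary regularity nor nondegeneracy is assumed. In logarithmic time $t$ the relative error vanishes identically, or is uniformly asymptotic to $\ee^{-\lambda t}\varphi$, or is uniformly asymptotic to $t^{-1/(\ell-2)}\varphi$, where $\varphi$ is an eigenfunction of the linearized operator. We also construct smooth domains on which the last alternative occurs, and we show that the exponents $\ell$ that occur are exactly $3$ and the rational numbers $\ell\ge4$.
\end{abstract}

\tableofcontents

\section{Introduction}
We study the behaviour near extinction of solutions to
\begin{equation}\label{CDP}\tag{CDP}
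u_\tau=\Delta u^m\ \text{ in }(0,\infty)\times\Omega,\qquad u=0\ \text{ on }(0,\infty)\times\partial\Omega,\qquad u(0)=u_0 .
\end{equation}
Here $\Omega\subset\RR^N$ is a bounded domain, by which we mean only a bounded connected open set, and
\begin{equation}\label{H0}\tag{H0}
m_s:=\frac{(N-2)_+}{N+2}<m<1,\qquad 0\le u_0\in L^q(\Omega)\setminus\{0\},\quad q\ge1,\quad q>\frac{N(1-m)}2 .
\end{equation}
The notion of solution is recalled in Subsection \ref{ss.basic}. The solution vanishes at a finite time $T>0$. Set $p=1/m$ and
\begin{equation}\label{resc}
u(\tau,x)=\big[(1-m)(T-\tau)\big]^{\frac1{1-m}}v^p(t,x),\qquad t=\frac1{1-m}\log\frac T{T-\tau}.
\end{equation}
Then $\partial_tv^p=\Delta v+v^p$. The solutions with separate variables correspond to the \emph{profiles}, that is, the solutions of
\begin{equation}\label{EDP}\tag{EDP}
-\Delta V=V^p,\qquad 0<V\in H^1_0(\Omega).
\end{equation}
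The \emph{relative error} is $h=v/V-1$. Its linearized equation is $h_t+Lh=0$, where
\[
L\varphi=-\frac1pV^{-p}\Delta(V\varphi)-\varphi,\qquad V\varphi\in H^1_0(\Omega).
\]
This operator is selfadjoint on $L^2(V^{p+1}\rd x)$ and has discrete spectrum. The profile is called nondegenerate if $\ker L=\{0\}$.

\medskip\noindent\textbf{Convergence to a profile.} On smooth domains, Berryman and Holland \cite{BH} obtained convergence of $v$ along subsequences, and Feireisl and Simondon \cite{FS} proved that the limit is unique. The Global Harnack Principle $v\asymp\mathrm{dist}(\cdot,\partial\Omega)$ is due to DiBenedetto, Kwong and Vespri \cite{DKV}. Bonforte, Grillo and V\'azquez \cite{BGV} used it, with boundary barriers, to show that $\|h(t)\|_\infty\to0$.

\medskip\noindent\textbf{Nondegenerate profiles.} Let $\lambda_*$ be the least positive eigenvalue of $L$. Bonforte and Figalli \cite{BF} proved that on generic $C^{2,\alpha}$ domains $h=O(\ee^{-\lambda_*t})$ in the weighted $L^2$ norm, and $h=O(\ee^{-\lambda_*t/4N})$ uniformly. Jin and Xiong \cite{JX1} obtained the rate $\lambda_*$ in uniform and stronger norms on smooth domains. Akagi \cite{A} and Akagi and Maekawa \cite{AM} treated $C^{1,1}$ domains by energy methods, and \cite{AM} contains optimality results.

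\medskip\noindent\textbf{Degenerate profiles.} On any smooth domain the decay is at least algebraic \cite{JX2}. Choi, McCann and Seis \cite{CMS} proved, again on smooth domains, that either $h=O(\ee^{-\lambda_*t})$ or $\|h(t)\|_\infty\ge c/t$, and in the first case they gave an expansion in eigenfunctions. Exponential decay holds under Morse--Bott type conditions \cite{CMS,AIM}, for instance for ground states of thin planar annuli \cite{AIM}. The rate and the shape of $h$ in the slow case are recorded as unknown by Choi and Seis \cite{CS}, and we know of no earlier example in which that case occurs. Choi and Hung \cite{CH} solved the corresponding problem for uniformly parabolic analytic flows on closed manifolds, a class that does not contain \eqref{CDP}.

\subsection{Statement of the main results}

\begin{thm}[Exact rates of convergence]\label{T1}
Let $\Omega\subset\RR^N$ be any bounded domain and assume \eqref{H0}. There is a profile $V$ such that $h=v/V-1$ tends to zero in $L^\infty(\Omega)$, and exactly one of the following holds.
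\begin{enumerate}[label=\rm(\alph*),itemsep=1pt]
\item $h(t)=0$ for all $t>0$, that is, $u$ has separate variables.
\item There are an eigenvalue $\lambda>0$ of $L$, a corresponding eigenfunction $\varphi\neq0$, and $\lambda'>\lambda$, such that
\[
\|h(t)-\ee^{-\lambda t}\varphi\|_{L^\infty(\Omega)}=O(\ee^{-\lambda't}).
\]
\item There are $\varphi\in\ker L\setminus\{0\}$ and $\ell\in\{3\}\cup(\QQ\cap[4,\infty))$ such that
\[
\lim_{t\to\infty}\big\|t^{\frac1{\ell-2}}h(t)-\varphi\big\|_{L^\infty(\Omega)}=0 .
\]
The exponent $\ell$ belongs to a finite set that depends only on $\Omega$, $m$ and $V$.
\end{enumerate}
\end{thm}

The list of exponents in (c) cannot be shortened.

\begin{thm}[All the slow rates occur]\label{T2}\leavevmode
\begin{enumerate}[label=\rm(\roman*),itemsep=1pt]
\item For every $N\ge2$, every $m\in(m_s,1)$ and every integer $\ell\ge3$, there are a smooth bounded domain in $\RR^N$ and initial data for which {\rm(c)} holds with exponent $\ell$. If $N=2$, these data contain a nonempty relatively open subset of $\{u_0\ge0:u_0^m\in H^1_0(\Omega)\}$, for the $H^1_0$ topology on $u_0^m$. If $N\ge3$, the same is true within the class of axially symmetric data.
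\item For every rational $\ell>4$ there are $N$, $m\in(m_s,1)$, a smooth bounded domain in $\RR^N$ and a solution for which {\rm(c)} holds with exponent $\ell$.
\end{enumerate}
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}[itemsep=1pt]
\item[(i)] In the original variables, the relative error is of exact order $(T-\tau)^{\lambda/(1-m)}$ in case (b), and $|\log(T-\tau)|^{-1/(\ell-2)}$ in case (c).
\item[(ii)] If $V$ is nondegenerate, Theorem \ref{T1} gives $\|h(t)\|_\infty=O(\ee^{-\lambda_*t})$ with no assumption on $\partial\Omega$. After a change of time unit, $\lambda_*$ is the rate $\lambda_m$ of \cite{BF}. By the nondegeneracy result of the preprint \cite{BCDT}, this covers all bounded convex planar domains, polygons included.
\item[(iii)] Theorem \ref{T2} shows that the exponential estimate of \cite{BF} is false without genericity, that no algebraic rate is valid on all smooth domains, and that the lower bound $c/t$ of \cite{CMS} is attained.
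\item[(iv)] The range of $m$ is optimal. If $N\ge3$ and $m\le m_s$, Pohozaev's identity shows that smooth star-shaped domains carry no profile.
\item[(v)] In Theorem \ref{T2}(ii) the dimension grows with the denominator of $\ell$. We do not determine which fractional exponents occur in a given dimension.
\end{itemize}
\end{rem}

In Section \ref{s.ghp} we prove $|v_t|\le Cv$ and $v\asymp V$ on any bounded domain. The curvature equation used there, and the idea of deriving weighted Sobolev inequalities from a positive solution, come from Jin and Xiong \cite{JX1}, after work on the Yamabe flow \cite{SS,Br}. In \cite{JX1} the Global Harnack Principle is an input. Here the order is reversed, and this is what removes the boundary from the argument. Section \ref{s.lin} contains the smoothing effects for $h$. Section \ref{s.en} gives convergence, by Simon's method \cite{Si}, and the exponential case. Section \ref{s.slow} treats the slow case and completes the proof of Theorem \ref{T1}. It adapts the proof of Thom's gradient conjecture by Kurdyka, Mostowski and Parusi\'nski \cite{KMP} and its extension in \cite{CH}. Theorem \ref{T2} is proved in Section \ref{s.ex}. Slowly converging solutions of geometric problems were constructed, by a different method, in \cite{AS,CCR}.

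\section{The Global Harnack Principle on arbitrary domains}\label{s.ghp}

\subsection{Basic theory}\label{ss.basic}
By \eqref{H0}, the embedding $H^1_0(\Omega)\subset L^{p+1}(\Omega)$ is compact. Put
\[
\So(w)=\|\nabla w\|_2^2/\|w\|_{p+1}^2,\qquad \So_\Omega=\inf_{H^1_0(\Omega)\setminus\{0\}}\So>0 .
\]
Let $\Omega_n\uparrow\Omega$ be an exhaustion by smooth domains. Let $u_{n,\delta}$ be the classical solution on $\Omega_n$ with initial datum $\min(u_0,n)+\delta$ and boundary value $\delta>0$. As $\delta\downarrow0$ it decreases to the solution $u_n$ of \eqref{CDP} on $\Omega_n$ with datum $\min(u_0,n)$. \emph{The solution} on $\Omega$ is the increasing limit $u=\lim u_n$. For smooth $\Omega$ it is the usual weak solution.

We use the following classical facts on the smooth domains $\Omega_n$; see \cite{BH,BC,DKV,V} and the survey \cite{BFs}. Here $U_n=u_n^m$, and $\G_n$, $\G$ are the Green operators of $\Omega_n$, $\Omega$.
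\begin{itemize}[itemsep=1pt]
\item For $\tau\ge\tau_0>0$ the $u_n$ are bounded uniformly in $n$. They are positive until their extinction times $T_n$, and $T_n\uparrow T<\infty$.
\item $\tau^{-1/(1-m)}u_n$ is nonincreasing in $\tau$, and $\G_nu_n(\tau)=\int_\tau^{T_n}U_n\,\rd\tau'$.
\item $\So(U_n(\tau))$ is nonincreasing, and $\|U_n(\tau)\|_{p+1}^{p-1}=(1-m)\int_\tau^{T_n}\So(U_n)\,\rd\tau'$.
\end{itemize}
Thus $u$ is positive and smooth in $(0,T)\times\Omega$, and $\So(U_n(\tau))$ is bounded in $n$ for each $\tau\in(0,T)$. Fix $t_0>0$. Letting $n\to\infty$ and rescaling, we find $\Lambda$ and $C$ such that, for $t\ge t_0/2$, $v(t)\in H^1_0(\Omega)$ and
\begin{equation}\label{basic}
\So(v)\le\Lambda,\qquad \So_\Omega\le\|v\|_{p+1}^{p-1}\le\Lambda,\qquad v_t\le Cv,\qquad \G(v^p)\le Cv .
\end{equation}
The constants in this section depend only on $\Omega,m,t_0,\Lambda$, and on $V$ when it appears. If $\Omega$ is smooth and $u_0^m\in H^1_0$, one can take $\Lambda=\So(u_0^m)$.

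By \eqref{basic}, $v(t)$ stays in a compact subset of $L^{p+1}\setminus\{0\}$. The Green function is bounded below on compact sets, so the last inequality in \eqref{basic} gives
\begin{equation}\label{pos}
v\ge c(\Omega')>0\quad\text{on }[t_0/2,\infty)\times\Omega',\qquad\text{for every }\Omega'\Subset\Omega .
\end{equation}

We shall use Moser's iteration in the following form.

\begin{lem}\label{moser}
Let $g\ge0$ be bounded and continuous for $t\in[0,s]$, and let $\nu_t$ be measures of bounded mass with positive continuous densities. Suppose that, for some $k\ge1$ and all $q\ge q_*>1$,
\[
\frac{\rd}{\rd t}\int g^q\,\rd\nu_t+c\,\|g^{q/2}\|^2_{L^{p+1}(\nu_t)}\le Cq^k\int g^q\,\rd\nu_t .
\]
Then $\|g(s)\|_\infty\le C'\|g(0)\|_{L^{q_*}(\nu_0)}$, with $C'=C'(c,C,k,q_*,p,s)$.
\end{lem}
\begin{proof}
Let $q_j=q_*(\frac{p+1}2)^j$, and divide $[0,s)$ into consecutive intervals $[t_j,t_{j+1})$ of length proportional to $q_j^{-k}$. By the inequality for $q_j$, at some time of the $j$-th interval we have $\|g\|_{q_{j+1}}^{q_j}\le Cq_j^k\|g(t_j)\|_{q_j}^{q_j}$. The inequality for $q_{j+1}$ and Gronwall's lemma carry this bound to $t_{j+1}$. Hence $\|g(t_{j+1})\|_{q_{j+1}}\le(Cq_j^k)^{1/q_j}\|g(t_j)\|_{q_j}$, and the product of these factors converges.
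\end{proof}

\subsection{A two-sided bound for the time derivative}

\begin{prop}\label{curv}
For $t\ge t_0$ we have $|v_t|\le Cv$ and $|\Delta v|\le Cv^p$.
\end{prop}
\begin{proof}
Set $R=-v^{-p}\Delta v=1-pv_t/v$. By \eqref{basic} it suffices to bound $R$ from above. We work on an interval $[t-t_0/2,t]$ with the approximations $u_{n,\delta}$, rescaled by \eqref{resc} and still denoted by $v$. For $n$ large and then $\delta$ small, they satisfy $\int v^{p+1}\le C$, and also \eqref{pos} on the finitely many sets $\Omega'$ used below, by Dini's theorem. A bound $v_t\ge-Cv$ passes to the limit.

The approximations are smooth and positive up to $\partial\Omega_n$, and $R=0$ there. Differentiating $Rv^p=-\Delta v$ gives
\[
R_t=m\,v^{-p-1}\operatorname{div}(v^2\nabla R)+(1-m)R(R-1),\qquad \partial_tv^{p+1}=(1+m)(1-R)v^{p+1}.
\]
Let $\rd\nu=v^{p+1}\rd x$, $M_q=\int R_+^q\,\rd\nu$ and $q_0=\frac{p+1}{p-1}$. For $q>1$ (regularizing $R_+^q$ at $R=0$ if $q<2$) we obtain
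\begin{equation}\label{Mq}
M_q'+\frac{4m(q-1)}q\int v^2\big|\nabla R_+^{q/2}\big|^2=(1-m)(q-q_0)(M_{q+1}-M_q).
\end{equation}
Each of the next three steps uses one third of the time interval.

\step{1}{The moment $M_{q_0}$.} Fix $q$ with $\max(1,q_0-1)<q<q_0$. By \eqref{Mq} and H\"older's inequality,
\[
M_q'\le-cM_{q+1}+CM_q\le-c'M_q^{1+1/q}+CM_q .
\]
So after a short time $M_q\le C$ and $\int M_{q+1}\,\rd t\le C$. Since $q_0<q+1$, we have $M_{q_0}\le C$ at some time shortly afterwards. From then on, \eqref{Mq} with $q=q_0$ gives
\begin{equation}\label{Mq0}
M_{q_0}\le C,\qquad \iint v^2\big|\nabla R_+^{q_0/2}\big|^2\le C .
\end{equation}

\step{2}{A Sobolev inequality for $\nu$.} For $\phi\in H^1_0(\Omega_n)$, integration by parts and H\"older's inequality give
\[
\int|\nabla(v\phi)|^2=\int v^2|\nabla\phi|^2+\int R\phi^2\rd\nu,\qquad \int R_+\phi^2\rd\nu\le M_{q_0}^{1/q_0}\|\phi\|^2_{L^{p+1}(\nu)} .
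\]
By compactness of the embedding, for each $\eta>0$ there is $\Omega'\Subset\Omega$ such that $\|w\|_{p+1}^2\le\eta\|\nabla w\|_2^2+C_\eta\int_{\Omega'}w^2$ on $H^1_0(\Omega)$. Take $w=v\phi$ and note that $\|w\|_{p+1}=\|\phi\|_{L^{p+1}(\nu)}$. By \eqref{pos} and \eqref{Mq0} we get, for small $\eta$,
\begin{equation}\label{sobnu}
\|\phi\|^2_{L^{p+1}(\nu)}\le2\eta\int v^2|\nabla\phi|^2+C_\eta\int\phi^2\rd\nu .
\end{equation}
Let $q_1=q_0(p+1)/2$. By \eqref{Mq0} and \eqref{sobnu}, $\int M_{q_1}^{2/(p+1)}\rd t\le C$, so $M_{q_1}\le C$ at some time. Moreover $M_{q_1+1}\le C\|R_+^{q_1/2}\|^2_{L^{p+1}(\nu)}$. Hence \eqref{Mq} and \eqref{sobnu}, with $\eta$ small, give $M_{q_1}'\le CM_{q_1}$, and $M_{q_1}$ remains bounded.

\step{3}{Iteration.} For $q\ge q_1$ and $\phi=R_+^{q/2}$ we have $M_{q+1}\le M_{q_1}^{1/q_1}\|\phi\|^2_{L^s(\nu)}$, where $s=\frac{2q_1}{q_1-1}$ lies in $(2,p+1)$. Interpolation gives $qM_{q+1}\le\eta\|\phi\|^2_{L^{p+1}(\nu)}+C_\eta q^kM_q$ for a fixed $k$. By \eqref{Mq} and \eqref{sobnu}, Lemma \ref{moser} applies to $R_+$, and $R\le C$ at time $t$.
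\end{proof}

\subsection{Comparison with a profile}

\begin{lem}\label{dg}
Let $a,b\in H^1_0(\Omega)$ be positive, with $|\Delta a|\le C_0a^p$ and $|\Delta b|\le C_0b^p$. There is $\varepsilon_0=\varepsilon_0(C_0,p,\So_\Omega)>0$ such that, if $k\ge1$ and $\|(a-kb)_+\|_{p+1}\le\varepsilon_0$, then $a\le2kb$.
\end{lem}
\begin{proof}
Let $k_j=k(2-2^{-j})$ and $g_j=(a-k_jb)_+\in H^1_0(\Omega)$. Where $g_{j+1}>0$ we have $k_{j+1}b^p\le a^p$ and $a\le2^{j+2}g_j$. Therefore
\[
\So_\Omega\|g_{j+1}\|_{p+1}^2\le\int|\nabla g_{j+1}|^2\le2C_0\int a^pg_{j+1}\le C\,2^{jp}\|g_j\|_{p+1}^{p+1}.
\]
Since $p+1>2$, we get $\|g_j\|_{p+1}\to0$ if $\|g_0\|_{p+1}$ is small enough.
\end{proof}

\begin{prop}[Global Harnack Principle]\label{ghp}
For any profile $V$ we have $C^{-1}V\le v(t)\le CV$ for all $t\ge t_0$.
\end{prop}
\begin{proof}
As $k\to\infty$, $\|(v(t)-kV)_+\|_{p+1}\to0$ uniformly in $t$, by compactness of the orbit. Also $\|(V-kv(t))_+\|_{p+1}\to0$ uniformly in $t$, by \eqref{pos}. Apply Lemma \ref{dg} twice, using Proposition \ref{curv}.
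\end{proof}

\section{The linearized equation and smoothing effects}\label{s.lin}

Let $\J(w)=\int\big(\frac12|\nabla w|^2-\frac1{p+1}w^{p+1}\big)$. We have $\|\nabla v(t)\|_2^2-\|\nabla v(s)\|_2^2=-\int(\Delta v(t)+\Delta v(s))(v(t)-v(s))$. Proposition \ref{curv} and dominated convergence then give $\J(v)'=-p\int v^{p-1}v_t^2$. Since $\J(v)$ is bounded, there are $t_n\to\infty$ along which this derivative tends to zero, so that $\partial_tv^p(t_n)\to0$ in $L^{(p+1)/p}$. By \eqref{basic}, a subsequence of $v(t_n)$ converges in $L^{p+1}$ to a profile $V$. We fix this $V$.

\subsection{The linearized operator}
Let $\rd\mu=V^{p+1}\rd x$, and write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2(\mu)$. On $\DD=\{\phi:V\phi\in H^1_0(\Omega)\}$ we have, by density of $C_c^\infty(\Omega)$,
\begin{equation}\label{sob}
\mathfrak a(\phi):=\int|\nabla(V\phi)|^2=\int V^2|\nabla\phi|^2+\int\phi^2\rd\mu,\qquad \mathfrak a(\phi)\ge\So_\Omega\|\phi\|^2_{L^{p+1}(\mu)} .
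\end{equation}
The last inequality is the ordinary Sobolev inequality for $V\phi$, so it holds on any bounded domain. Thus $\mathfrak a$ is a Dirichlet form. Its operator $A=-V^{-p}\Delta(V\,\cdot)$ has compact resolvent, $A\ge1$, $A1=1$, and $L=A/p-1$.

The semigroup $\ee^{-sA}$ contracts $L^\infty$. By \eqref{sob} and Lemma \ref{moser} it maps $L^2(\mu)$ into $L^\infty$. Hence eigenfunctions are bounded, and Duhamel's formula gives
\begin{gather}
\|\phi\|_\infty\le C_s\|\phi\|+Cs\|L\phi\|_\infty\qquad(0<s\le1),\label{ell}\\
\|g(t)\|_\infty\le C\|g(t-1)\|+C\sup_{[t-1,t]}\|g_t+Lg\|_\infty .\label{duh}
\end{gather}

\subsection{The equation for the relative error}
Put $\NL(h)=\frac1p\big((1+h)^p-1-ph\big)$, $\M(h)=Lh-\NL(h)$ and $\beta=(1+h)^{p-1}$. The energy $\E(h)=\frac1p\big[\J(V(1+h))-\J(V)\big]$ has gradient $\M$ in $L^2(\mu)$, and along the flow
\begin{equation}\label{eqh}
\beta h_t=-\M(h),\qquad \E'=-D^2,\qquad D^2:=\int\beta h_t^2\,\rd\mu .
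\end{equation}
By Section \ref{s.ghp}, the functions $\beta$, $1/\beta$, $h_t$ and $Lh$ are bounded for $t\ge t_0$. Interior smoothness and dominated convergence show that $h_t$ and $Lh$ are continuous in time with values in $L^2(\mu)$. If $1+g$ and $1+h$ are bounded above and below, Taylor's formula gives
\begin{equation}\label{taylor}
\E(h)=\E(g)+\langle\M(g),h-g\rangle+\tfrac12\langle L(h-g),h-g\rangle+O\big((\|g\|_\infty+\|h\|_\infty)\|h-g\|^2\big).
\end{equation}

\begin{lem}[Smoothing effects]\label{smooth}
For $s\ge1$ we have $\|h(t)\|\le C\|h(s)\|$ on $[s,s+3]$, and $\|h(t)\|_\infty\le C\|h(s)\|$ on $[s+1,s+3]$. Moreover
\[
\varepsilon(t):=\|h(t)\|_\infty+\|h_t(t)\|_\infty\le C\|h(t-3)\|\qquad(t\ge4).
\]
\end{lem}
\begin{proof}
Let $\tilde h$ be either $0$ or a time translate of $h$, and let $g=h-\tilde h$. Write $(1+h)^p-(1+\tilde h)^p=bg$, where $b=p\int_0^1(1+\tilde h+\sigma g)^{p-1}\rd\sigma$. Then $b$, $1/b$ and $b_t$ are bounded, and $bg_t+Ag=(b-b_t)g$. Testing with $|g|^{q-2}g\in\DD$ gives
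\begin{equation}\label{test}
\frac{\rd}{\rd t}\int b|g|^q\rd\mu+2\mathfrak a(|g|^{q/2})\le Cq\int b|g|^q\rd\mu\qquad(q\ge2).
\end{equation}
Gronwall's lemma, \eqref{sob} and Lemma \ref{moser} give the first two bounds, for $g$ in place of $h$. Applied to difference quotients, they yield $\|h_t(s+3)\|_\infty\le C\|h_t(s')\|$ for $s'\in[s+1,s+2]$.

By \eqref{test} with $q=2$ and \eqref{taylor}, $\E\le C\|h(s)\|^2$ at some time in $[s,s+1]$. Also $\E(s+2)\ge-C\|h(s)\|^2$. Hence $\int_{s+1}^{s+2}D^2\le C\|h(s)\|^2$, and we can choose $s'$ with $\|h_t(s')\|\le C\|h(s)\|$.
\end{proof}

\section{Nonlinear energy method}\label{s.en}

\subsection{The reduced energy and convergence}
Let $\K=\ker L$ and let $\Pi$ be the orthogonal projection onto $\K$. By \eqref{ell}, $L^{-1}$ is bounded on $\K^\perp\cap L^\infty$, and $\NL$ is analytic near $0$ in $L^\infty$. The implicit function theorem gives an analytic map $z\mapsto\Phi(z)\in\K^\perp\cap L^\infty$, for small $z\in\K$, with $\Phi(z)=O(|z|^2)$ and $L\Phi(z)=(1-\Pi)\NL(z+\Phi(z))$. The \emph{reduced energy} $f(z)=\E(z+\Phi(z))$ is analytic, and
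\[
\nabla f(z)=\M(z+\Phi(z)),\qquad f(z)=O(|z|^3).
\]

\begin{lem}\label{LS}
There is $\theta\in[\frac12,1)$ such that the following holds if $h$ is in the domain of $L$ and $\|h\|_\infty$ is small. With $z=\Pi h$ and $y=h-z-\Phi(z)$,
\begin{gather*}
\|y\|+\|Ly\|\le C\|\M(h)\|,\qquad |\Pi\M(h)-\nabla f(z)|\le C\|h\|_\infty\|\M(h)\|,\\
|\E(h)-f(z)|\le C\|\M(h)\|^2,\qquad |\E(h)|^\theta\le C\|\M(h)\| .
\end{gather*}
\end{lem}
\begin{proof}
Pointwise, $\M(h)=\nabla f(z)+Ly+O(\|h\|_\infty|y|)$. Projecting onto $\K^\perp$ and $\K$ gives the first two bounds. The third follows from \eqref{taylor}. The fourth follows from these and from \L ojasiewicz's inequality $|f|^\theta\le C|\nabla f|$.
\end{proof}

On any time interval where $\|h\|_\infty$ is small and $\E>0$, we therefore have
\begin{equation}\label{length}
\|h_t\|\le CD\le-C(\E^{1-\theta})' .
\end{equation}

\begin{prop}\label{conv}
$\varepsilon(t)\to0$ as $t\to\infty$, and $\|h(t)\|\le C\E(t)^{1-\theta}$ for large $t$.
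\end{prop}
\begin{proof}
We know that $\|h(t_n)\|\to0$. As $Lh$ is bounded, $\E(t_n)\to0$, and so $\E\ge0$ at all times. If $\E$ vanishes at some time, then $h$ is constant from then on, hence zero. Assume therefore that $\E>0$, and fix a small $\eta>0$. As long as $\|h\|\le\eta$ on $[t_n,t]$, Lemma \ref{smooth} allows us to use \eqref{length} on $[t_n+1,t]$. This gives $\|h(t)\|\le C\|h(t_n)\|+C\E(t_n)^{1-\theta}$, which is less than $\eta$ for large $n$. So the bound holds for all $t\ge t_n$, and $\|h(t)\|\to0$. Now apply Lemma \ref{smooth}, and integrate \eqref{length} over $[t,\infty)$.
\end{proof}

\subsection{Selection of an eigenvalue}
The next proof uses a Dirichlet quotient, as in the classical theory of backward uniqueness \cite{AN}.

\begin{prop}\label{freq}
Either $h(t)=0$ for all $t>0$, or $h(t)\ne0$ for all $t>0$. In the second case $Y=\int\beta h^2\rd\mu$ satisfies $(\log Y)'\to-2\lambda$, where $\lambda\ge0$ is an eigenvalue of $L$.
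\end{prop}
\begin{proof}
While $Y>0$, set $Q=\langle(L+1)h,h\rangle/Y\ge c>0$ and $w=\beta^{-1}(L+1)h-Qh$. Then $w$ is orthogonal to $h$ in $L^2(\beta\mu)$, and \eqref{eqh} reads $h_t=-w-(Q-1)h+O(\varepsilon|h|)$. Since $\beta_t=O(\varepsilon)$,
\[
(\log Y)'=-2(Q-1)+O(\varepsilon),\qquad Q'Y=2\int\beta wh_t\,\rd\mu-Q\int\beta_th^2\rd\mu .
\]
Since $\varepsilon$ is bounded on $[t_0,\infty)$, it follows that
\begin{equation}\label{Q}
Q'\le-\frac1Y\int\beta w^2\rd\mu+C\varepsilon Q .
\end{equation}
So $Q$ stays bounded on bounded intervals, and $Y$ cannot reach $0$ in finite time. Conversely, by \eqref{test}, $Y$ cannot leave $0$. As $t_0>0$ is arbitrary, the first assertion follows.

Let $I$ be a compact interval disjoint from the spectrum of $L+1$. We have $(L+1-Q)h=\beta w+Q(\beta-1)h$ and $\varepsilon\to0$. Hence \eqref{Q} gives $Q'\le-c_I<0$ at all large times with $Q\in I$. The spectrum being discrete, $Q$ converges to an eigenvalue $1+\lambda$ of $L+1$, or to $\infty$. In the latter case $Y$ decays exponentially, $\varepsilon$ is integrable by Lemma \ref{smooth}, and \eqref{Q} shows that $Q$ is bounded, a contradiction. Finally $\lambda\ge0$, because $Y\to0$.
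\end{proof}

We now write \eqref{eqh} as
\begin{equation}\label{semi}
h_t+Lh=\mathsf F:=\NL(h)+(1-\beta)h_t,\qquad \|\mathsf F(t)\|_\infty\le C\varepsilon(t)^2\le C\|h(t-3)\|^2 .
\end{equation}

\begin{prop}\label{fast}
If $\lambda>0$, then alternative {\rm(b)} holds. If $\lambda=0$, then $z=\Pi h$ and $r=|z|$ satisfy, for large $t$,
\begin{equation}\label{neutral}
r>0,\qquad \|h-z\|_\infty\le Cr^2,\qquad c\,r^{\ell_0}\le\E\le Cr^3,\qquad\text{where }\ell_0=\frac1{1-\theta}.
\end{equation}
\end{prop}
\begin{proof}
Let $\lambda>0$, so that $\|h(t)\|=\ee^{-(\lambda+o(1))t}$. Choose $\lambda'\in(\lambda,2\lambda)$ below the next eigenvalue. Then $\|\mathsf F\|_\infty=O(\ee^{-\lambda't})$. In \eqref{semi}, integrate the modes with eigenvalue at most $\lambda$ from $+\infty$, and the others from a finite time. This gives $\|h-\ee^{-\lambda t}\varphi\|=O(\ee^{-\lambda't})$ with $L\varphi=\lambda\varphi$. The decay rate of $\|h\|$ forces $\varphi\neq0$, and \eqref{duh} gives the uniform estimate.

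Let $\lambda=0$. For every $\eta>0$ we have $\|h(s)\|\le2\ee^{\eta|s-t|}\|h(t)\|$ for large $s,t$. In particular $\varepsilon\le C\|h\|$ and $\|\mathsf F\|_\infty\le C\|h\|^2$. Take $2\eta$ smaller than the modulus of every nonzero eigenvalue. Integrating the negative modes from $+\infty$ and the positive ones from a finite time, we get $\|h-z\|\le C\|h\|^2$. Hence $r\sim\|h\|$, and \eqref{duh} gives $\|h-z\|_\infty\le Cr^2$. By \eqref{semi}, $\|Lh\|\le Cr$, so $\E=\frac12\langle Lh,h-z\rangle+O(r^3)=O(r^3)$. The lower bound for $\E$ is in Proposition \ref{conv}.
\end{proof}

\section{Algebraic decay and proof of Theorem \ref{T1}}\label{s.slow}

\subsection{Characteristic exponents}
Write $\partial_rf$ and $\nabla'f$ for the radial and tangential parts of $\nabla f$. Fix a constant $K\ge4(\ell_0+1)$, and let
\[
W=\{z:\ f>0,\ r|\nabla f|\le4Kf\}.
\]
The following lemma is a variant of results of \cite{KMP}. Its proof uses standard properties of globally subanalytic sets \cite{DM}: curve selection, subanalytic choice, Puiseux expansions in one variable, and the finiteness of countable subanalytic subsets of $\RR$.

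\begin{lem}\label{sub}
There are a finite set $\Z\subset\{3\}\cup(\QQ\cap[4,\infty))$ and $\delta\in(0,1]$ such that, near the origin, $W$ is a disjoint union of sets $W_\ell$, $\ell\in\Z$, with the following properties.
\begin{enumerate}[label=\rm(\roman*),itemsep=1pt]
\item On $W_\ell$ we have $f\asymp r^\ell$ and $|r\partial_rf/f-\ell|\le r^\delta$.
\item Given $\ell\in\Z$ and $\alpha>0$, there is $\kappa\in[\frac12,1)$ such that, at the points of $W_\ell$ where $r$ and $|f/r^\ell-\alpha|$ are small,
\[
|f/r^\ell-\alpha|^\kappa\le Cb,\qquad b:=r|\nabla'f|/f+r^{\delta/4}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
A subanalytic arc in $W$ tending to $0$ can be written $z=r\omega(r)$, with $|\omega|=1$ and $r|\omega'|\to0$. Along it $f\sim\alpha r^\ell$ for some $\alpha>0$ and some rational $\ell\ge3$, and
\begin{equation}\label{arc}
\frac rf\frac{\rd f}{\rd r}=\frac{r\partial_rf}f+o\Big(\frac{r|\nabla'f|}f\Big).
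\end{equation}
Thus $r\partial_rf/f\to\ell$. Since $r\partial_rf-3f=O(r^4)$, either $\ell=3$ or $\ell\ge4$.

Let $\Z$ be the set of limit values of $r\partial_rf/f$ on $W$ at the origin. It is subanalytic, and by curve selection it consists of such exponents $\ell$. So it is finite. The supremum of $\mathrm{dist}(r\partial_rf/f,\Z)$ over $W\cap\{|z|=r\}$ is subanalytic in $r$ and tends to zero. Hence it is at most $r^\delta$ for some rational $\delta\in(0,1]$. This defines the sets $W_\ell$. Along each arc in $W_\ell$ the ratio $f/r^\ell$ has a finite positive limit, so curve selection gives (i).

For (ii), let $\psi(s)$ be the infimum of $b$ over the points of $W_\ell$, in a fixed small ball, where $|f/r^\ell-\alpha|=s$. There is nothing to prove unless $\psi(s)\to0$ as $s\downarrow0$. In that case choose a subanalytic arc $z(s)$ of such points with $b\le\psi(s)+s$. It tends to $0$, because $b\ge r^{\delta/4}$. Along it $s$ is a Puiseux series in $r$ vanishing at $0$, so \eqref{arc} and (i) give
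\[
s\le C\Big|r\frac{\rd}{\rd r}\frac f{r^\ell}\Big|=O(r^\delta)+o\big(r|\nabla'f|/f\big)=o(b).
\]
Hence $s=o(\psi(s))$, and the Puiseux expansion of $\psi$ starts with an exponent less than $1$.
\end{proof}

\subsection{The dynamics of the neutral modes}
Consider any solution of \eqref{eqh} at a time when $\|h\|_\infty$ is small. By Lemma \ref{LS},
\begin{equation}\label{sys}
|z'+\nabla f(z)|\le C\|h\|_\infty D,\qquad |\nabla f(z)|\le(1+C\|h\|_\infty)D,\qquad |\E-f(z)|\le CD^2 .
\end{equation}
In particular $|z'|\le2D$ and $|\nabla f|\le2D$. If $r>0$ and $\E>0$, we call the time \emph{critical} when $rD\le K\E$. At a noncritical time,
\begin{equation}\label{noncrit}
-\Big(\log\frac{\E}{r^q}\Big)'\ge\frac{D^2}\E-\frac{2qD}r\ge\frac{D^2}{2\E}>0\qquad\text{for }0<q\le K/4 .
\end{equation}
At a critical time $|f/\E-1|\le CK^2\E/r^2$, so $z\in W$ if $\E/r^2$ is small. By Lemma \ref{sub}(i), a time at which $\E=r^q$, with $q>2$, $q\notin\Z$ and $r$ small, cannot be critical. This proves the next statement.

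\begin{lem}\label{cross}
Let $2<q\le K/4$ and $q\notin\Z$. If $\|h\|_\infty$ is small enough and $\E=r^q>0$, then $(\E/r^q)'<0$.
\end{lem}

\begin{prop}\label{slow}
If $\lambda=0$, there are $\ell\in\Z$, $\alpha>0$ and $\varphi\in\K\setminus\{0\}$ such that $\E/r^\ell\to\alpha$ and $t^{1/(\ell-2)}z(t)\to\varphi$.
\end{prop}
\begin{proof}
All times below are large. By \eqref{neutral}, we can replace $\|h\|_\infty$ by $r$ in \eqref{sys}, and $f=\E(1+O(r))$ at critical times.

\step{1}{The exponent.} By \eqref{neutral} and Lemma \ref{cross}, $\log\E/\log r$ converges to some $\ell\in[3,\ell_0]$. There are arbitrarily large critical times, since otherwise $\E/r^{\ell_0+1}$ would eventually decrease by \eqref{noncrit}, against \eqref{neutral}. Hence $\ell\in\Z$, and $z\in W_\ell$ at critical times.

\step{2}{A monotone quantity.} At critical times, Lemma \ref{sub}(i) and \eqref{sys} give $D\asymp\E/r$ and
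\begin{equation}\label{rad}
-r'=\partial_rf+O(rD)=\frac{\ell\E}r\big(1+O(r^\delta)\big).
\end{equation}
Therefore, at these times,
\[
-\Big(\log\frac\E{r^\ell}\Big)'=\frac{D^2-(\partial_rf)^2+O(r^\delta D^2)}\E\ge\frac{|\nabla'f|^2-Cr^\delta D^2}\E,\qquad -(r^{\delta/2})'\ge c\,\frac{r^{\delta/2}D^2}\E .
\]
At noncritical times we have \eqref{noncrit} and $|(r^{\delta/2})'|\le r^{\delta/2}D^2/\E$. Let $B=|\nabla'f|+r^{\delta/4}D$ at critical times and $B=D$ at the others. In both cases $G=\log(\E/r^\ell)+r^{\delta/2}$ satisfies
\begin{equation}\label{G}
-G'\ge cB^2/\E>0 .
\end{equation}
As $G$ is bounded along the critical times, it decreases to a finite limit $\log\alpha$. Thus $\E/r^\ell\to\alpha$.

\step{3}{The direction.} We claim that $(G-\log\alpha)^\kappa\le CrB/\E$. At noncritical times $rB/\E>K$, and the claim is clear. At critical times $rB/\E\ge cb$ and $G-\log\alpha\le C|f/r^\ell-\alpha|+Cr^{\delta/2}$, so it follows from Lemma \ref{sub}(ii) and $\kappa\ge\frac12$. By \eqref{sys}, \eqref{G} and the claim,
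\[
|(z/r)'|\le CB/r\le-C\big((G-\log\alpha)^{1-\kappa}\big)' .
\]
So $z/r$ has finite length and converges.

\step{4}{The rate.} Let $X=r^{2-\ell}$. At critical times $X'=\ell(\ell-2)\alpha+o(1)$, by \eqref{rad}. At noncritical times
\[
1+|X'|\le C\frac{rD}\E\le C\Big(\frac{rD}\E\Big)^2\le CX|G'| .
\]
Hence $X'=\ell(\ell-2)\alpha+o(1)+\omega(t)X$ with $\omega$ integrable at infinity. An integrating factor gives $X(t)/t\to\ell(\ell-2)\alpha$. Together with Step 3, this proves the proposition.
\end{proof}

\subsection{Conclusion: proof of Theorem \ref{T1}}
Proposition \ref{conv} gives $\|h(t)\|_\infty\to0$. By Proposition \ref{freq}, either (a) holds or $h$ selects an eigenvalue $\lambda\ge0$. If $\lambda>0$, Proposition \ref{fast} gives (b). If $\lambda=0$, Proposition \ref{slow} and \eqref{neutral} give (c). For $K=4(\ell_0+1)$ the set $\Z$ is determined by $f$, hence by $\Omega$, $m$ and $V$. The three alternatives clearly exclude one another.\qed

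\section{Domains with slow convergence: proof of Theorem \ref{T2}}\label{s.ex}

\subsection{Prescribing the reduced energy}
Assume that $d=2$ and $p>1$, or that $d\ge3$ and $p<\frac{d+2}{d-2}$ is close enough to $\frac{d+2}{d-2}$. Then least-energy solutions of \eqref{EDP} on the slab $\RR^{d-1}\times(0,1)$ are nondegenerate up to translations, by Dancer \cite{D} and Dancer and Yan \cite{DY}. We use two consequences for a least-energy solution $V_0$ on the annulus $\mathcal A=\{\varrho<|x|<\varrho+1\}\subset\RR^d$, rotated so that its maximum is on the positive $x_d$-axis; see \cite[Sections 1--2]{AIM}.
\begin{itemize}[itemsep=1pt]
\item As $\varrho\to\infty$, $V_0(\cdot+\varrho e_d)$ converges in $H^1(\RR^d)$, along subsequences, to a least-energy solution on the slab.
\item For large $\varrho$, the kernel of $-\Delta-pV_0^{p-1}$ in $H^1_0(\mathcal A)$ has dimension $d-1$.
\end{itemize}
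Moreover $V_0$ has Morse index one and is axially symmetric \cite{P}. Its rotations $V_\omega$, $\omega\in\mathbb S^{d-1}$, form a manifold whose tangent space at $V_0$ is this kernel.

We take either $N=d$, or $N>d=2$. In the second case the domain will be invariant under the group $O(N-1)$ acting on the last $N-1$ variables. All function spaces are then restricted to invariant functions, a class that the flow preserves.

\begin{prop}\label{real}
Let $P(\sigma)=O(|\sigma|^3)$ be a polynomial on $\RR^{d-1}$ of degree at most $n$. There are a smooth bounded domain $\Omega\subset\RR^N$ and a profile $V$ such that $\dim\K=d-1$ and the constants are the only eigenfunctions of $L$ with negative eigenvalue. Moreover, there are a bounded linear map $\Sigma:L^2(\mu)\to\RR^{d-1}$, bijective on $\K$, and a smooth family $h_\sigma\in\DD\cap L^\infty$, with $h_0=0$ and $\partial_\sigma h_\sigma|_{\sigma=0}\in\K$, such that for some $\gamma>0$
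\[
\Sigma h_\sigma=\sigma,\qquad F(\sigma):=\E(h_\sigma)=\gamma P(\sigma)+O(|\sigma|^{n+1}),\qquad \langle\M(h_\sigma),y\rangle=\nabla F(\sigma)\cdot\Sigma y\quad(y\in\DD).
\]
\end{prop}
\begin{proof}
\step{1}{The boundary flux.} For a polynomial $\xi$ of degree at most $n$ on $\mathbb S^{d-1}$, let
\[
\Gamma_\xi(\omega)=-\frac12\int_{|x|=\varrho+1}|\partial_\nu V_\omega|^2\,\xi(x/|x|).
\]
If $\xi$ is a spherical harmonic of degree $j$, the Funk--Hecke formula gives $\Gamma_\xi=c_j(\varrho)\xi$. Apply Rellich's identity with the vector field $\chi(x)(|x|-\varrho)x/|x|$, and use the strong convergence of $V_0$. The choice $\chi=1$ shows that $\int_{|x|=\varrho+1}|\partial_\nu V_0|^2$ stays bounded below. A cutoff $\chi$ shows that the part of this integral outside $B_M(\varrho e_d)$ is small for large $M$, uniformly in large $\varrho$. So the normalized flux, seen on $\mathbb S^{d-1}$, tends to the Dirac mass at $e_d$, and $c_j/c_0\to1$ for each $j$.

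Fix $\varrho$ so large that $c_0,\dots,c_n\ne0$. Then $\Gamma_\xi$ ranges over all polynomials of degree at most $n$, and its $n$-jet at $e_d$ can be prescribed arbitrarily.

\step{2}{Perturbation.} For small $\xi$ and $\epsilon$, let $\mathcal A_\xi=\{\varrho<|x|<\varrho+1+\xi(x/|x|)\}$ and
\[
\J_{\xi,\epsilon}(w)=\int_{\mathcal A_\xi}\Big(\frac12|\nabla w|^2-\frac{w^{p+1}}{p+1}\Big)(1+\epsilon x_d)^{N-d}\,\rd x .
\]
Pull this functional back to $\mathcal A$ by diffeomorphisms that depend smoothly on $\xi$. Consider $w\in C^{2,\alpha}(\overline{\mathcal A})$ near $V_0$ and vanishing on the boundary. The Euler--Lagrange operator is then smooth in $(w,\xi,\epsilon)$ with values in $C^\alpha$, because $w^p=V_0^p(w/V_0)^p$ and Hopf's lemma applies to $V_0$. Let $\psi_i$ be a basis of the kernel, orthonormal in $L^2(V_0^{p-1})$. The implicit function theorem gives smooth $w$ and $\kappa_i$, depending on $(\sigma,\xi,\epsilon)$, with
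\[
\int(w-V_0)\psi_iV_0^{p-1}=\sigma_i,\qquad \J_{\xi,\epsilon}'(w)=\sum_i\kappa_i\psi_iV_0^{p-1}.
\]
The function $\tilde F=\J_{\xi,\epsilon}(w)$ satisfies $\partial_{\sigma_i}\tilde F=\kappa_i$. For $\xi=0$ and $\epsilon=0$ we have $w=V_{\omega(\sigma)}$, where $\omega(\sigma)$ is a chart of the sphere. There $\tilde F$ is constant in $\sigma$, and by Hadamard's formula its derivative in the direction $\xi$ is $\Gamma_\xi(\omega(\sigma))$.

By Step 1, the map from $\xi$ to the $n$-jet of $\tilde F(\sigma)-\tilde F(0)$ at $\sigma=0$ is a submersion at $\xi=0$, $\epsilon=0$. So, for small $\epsilon>0$, we can choose a small $\xi$ for which this jet is a small positive multiple of $P$.

\step{3}{The domain.} If $N=d$, take $\Omega=\mathcal A_\xi$. If $N>d=2$, take
\[
\Omega=\{(x_1,x')\in\RR\times\RR^{N-1}:(x_1,|x'|-1/\epsilon)\in\mathcal A_\xi\},
\]
for which $\J$ is a constant multiple of $\J_{\xi,\epsilon}$ on invariant functions. Since $\kappa=O(|\sigma|^2)$, the function $V=w|_{\sigma=0}$ is a profile, and the $d-1$ derivatives $\partial_{\sigma_i}w|_{\sigma=0}$ solve its linearized equation. By continuity of the eigenvalues there is no further kernel, and there is exactly one negative eigenvalue. It remains to set $h_\sigma=w/V-1$ and $(\Sigma y)_i=\int Vy\,\psi_iV_0^{p-1}$, the integral being computed on $\mathcal A$.
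\end{proof}

Let $h\in\DD$ with $\|h\|_\infty$ small, and put $\sigma=\Sigma h$, $y=h-h_\sigma$ and $\Xi_0(h)=\int y\,\rd\mu$. The form $\langle Ly,y\rangle$ is coercive on $\{\Sigma y=0,\ \int y\,\rd\mu=0\}$, because $\Sigma$ is bijective on $\K$. Hence \eqref{taylor} gives
\begin{equation}\label{coer}
\Xi_0(h)=0\quad\Longrightarrow\quad \E(h)\ge F(\sigma)+c\|y\|^2 .
\end{equation}
In any case $|\Pi h|\le C(|\sigma|+\|y\|)$.

\subsection{A shooting argument}

\begin{lem}\label{shoot}
Let $V$ be a profile on a smooth domain, $\ell\ge3$, and $\mathcal C$ a connected component of $\K\setminus\{0\}$. Let $\Xi$ be a continuous map from a neighbourhood of $0$ in $L^2(\mu)$ to $\RR^j$ such that, for $h\in\DD$ with $\|h\|_\infty$ small,
\begin{equation}\label{link}
\Pi h\in\mathcal C,\quad \Xi(h)=0\qquad\Longrightarrow\qquad \E(h)\ge c|\Pi h|^\ell .
\end{equation}
Given $C_0$, let $r_0$ be small enough. Let $\zeta\mapsto g_\zeta\in\DD\cap L^\infty$ be continuous on a closed $j$-cell $\mathcal B$, with
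\[
\|g_\zeta\|_\infty\le C_0r_0,\qquad \Pi g_\zeta\in\mathcal C,\qquad |\Pi g_\zeta|\ge r_0/C_0,\qquad \E(g_\zeta)\le C_0r_0^\ell .
\]
Assume that on $\partial\mathcal B$ we have $\E(g_\zeta)\le C_0r_0^{\ell+1}$ and that $\zeta\mapsto\Xi(g_\zeta)$ has nonzero degree there. Then one of the data $u_0^m=V(1+g_\zeta)$ satisfies {\rm(c)} with profile $V$ and exponent $\ell$. The same is true for every continuous family of nonnegative data uniformly close enough to this one in $H^1_0$.
\end{lem}
\begin{proof}
Take $K\ge4(\max(\ell,\ell_0)+1)$ in Section \ref{s.slow}. Choose $2<q<\ell<q'<\ell+1$ with $\Z\cap[q,q']\subset\{\ell\}$. We rescale all the solutions by \eqref{resc}, with the fixed number $T_*=1/(1-m)$ in place of their own extinction times. Then $h$ solves \eqref{eqh} until extinction, and $h(0)=g_\zeta$.

\step{1}{The interval $[0,1]$.} Comparison with the solutions $h$ that are constant in space gives $\|h\|_\infty\le Cr_0$. By \eqref{eqh}, $\Pi(h+\NL(h))'=\Pi\NL(h)$, so $z(t)=z(0)+O(r_0^2)$. Also $\E$ is nonincreasing. Hence on $[0,1]$ we have $z\in\mathcal C$ and $\E<r^q$, and $\E<r^{q'}$ if $\zeta\in\partial\mathcal B$. By \eqref{link}, $\Xi(h(t))\neq0$ on $\partial\mathcal B$. So $\Xi(h(1))$ has nonzero degree there.

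\step{2}{Bounds for $t\ge1$.} The present $v$ is a scalar multiple of the one in Section \ref{s.ghp}, taken at a time bounded away from zero. While $\|h\|$ is small, Proposition \ref{ghp} shows that the factor is comparable to $1$. Then $Lh$ is bounded by Proposition \ref{curv}, uniformly in the data, and \eqref{ell} shows that $\|h\|_\infty$ is small too. By these bounds and the $L^1$ contraction, $h\in L^2(\mu)$ and $\E$ are continuous in $t$ and in $u_0^m\in H^1_0$. In particular the conclusions of Step 1 at $t=1$, which are all that we use below, persist for nearby families.

\step{3}{The stopping time.} Let $t_\zeta$ be the first time $t\ge1$ with $\E\le r^{q'}$. Before $t_\zeta$ we have $\E>0$. So \eqref{length} keeps $\|h\|$ small, and Lemma \ref{cross} keeps $\E<r^q$. In particular $z$ stays in $\mathcal C$.

If $1<t_\zeta<\infty$, then $r(t_\zeta)>0$. Indeed, otherwise $\E\le r^q=O((t_\zeta-t)^q)$, so $D(t_\zeta)=0$, and $h(t_\zeta)=0$ by Lemma \ref{LS}. This contradicts Proposition \ref{freq}.

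Suppose that every $t_\zeta$ is finite. By Lemma \ref{cross} the level $\E=r^{q'}$ is crossed transversally, so $t_\zeta$ is continuous in $\zeta$. It equals $1$ on $\partial\mathcal B$. By \eqref{link}, the map $\zeta\mapsto\Xi(h(t_\zeta))$ has no zero in $\mathcal B$. This contradicts Step 1.

\step{4}{Conclusion.} For some $\zeta$, therefore, $h$ stays small and $r^{q'}<\E<r^q$ for all $t\ge1$. This solution has extinction time $T_*$, and by Theorem \ref{T1} $h$ tends to a small $h_\infty$ with $\M(h_\infty)=0$. Lemma \ref{LS} gives $\E(h_\infty)=0$, hence $\Pi h_\infty=0$, hence $h_\infty=0$. Alternative (a) is excluded because $\E>0$. In case (b) we would have $\E(t)\ge c\|h(t+1)-h(t)\|^2\ge c\,\ee^{-2\lambda t}$ and $r=O(\ee^{-\lambda t})$, against $\E<r^q$. So (c) holds. By Proposition \ref{slow} its exponent is in $\Z\cap[q,q']$, and so equals $\ell$.
\end{proof}

\subsection{Integer exponents}
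Apply Proposition \ref{real} with $d=2$, $P=\sigma^\ell$ and $n=\ell$. Let $\mathcal C$ be the half-line spanned by $\partial_\sigma h_\sigma|_{\sigma=0}$, and let $\Xi=\Xi_0$. If $\sigma\ge0$, \eqref{link} follows at once from \eqref{coer}. If $\sigma<0$ and $\Pi h\in\mathcal C$, then $\|y\|\ge c|\sigma|$, and \eqref{coer} again gives \eqref{link}.

Take $g_s=(1+s)(1+h_{r_0})-1$, for $|s|\le r_0^{5/4}$. Since $\langle L1,1\rangle<0$ and $F'(r_0)=O(r_0^{\ell-1})$, \eqref{taylor} gives $\E(g_s)\le Cr_0^\ell-cs^2$. This is negative at the endpoints. Also $\Xi_0(g_s)=s(\mu(\Omega)+o(1))$ as $r_0\to0$, because $\K$ is orthogonal to the constants. So Lemma \ref{shoot} applies.

It also applies to the family $(1+s)U_0$, for every $U_0\ge0$ close to $V(1+h_{r_0})$ in $H^1_0$. Multiplying the datum by a constant does not change the function $v$ of \eqref{resc}. Hence every such datum $u_0^m=U_0$ satisfies (c) with exponent $\ell$. This proves Theorem \ref{T2}(i).

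\subsection{Rational exponents}
Write $\ell=w/k>4$ with integers $w$ and $k\ge2$. For $a=(a_0,\dots,a_k)$, give $a_i$ the weight $2k+i$. Let $\Theta(a)\in\RR^{2k-1}$ have the components
\[
a_0a_{i+1}-a_1a_i,\qquad a_i^2-a_{i-1}a_{i+1}\qquad(1\le i\le k-1),\qquad a_k^2-a_0^3 .
\]
It vanishes on the curve $a_i(\rho)=\rho^{2k+i}$. The weights of the monomials of degree $j$ fill the integers of $[2kj,3kj]$. So there is a monomial $M(a)$ of degree at least $4$ and of weight $2w>8k$. We claim that, near $0$,
\begin{equation}\label{alg}
|a||\Theta(a)|+M(a)\ge c|a|^\ell .
\end{equation}

Suppose instead that the left side is at most $o(|a|^\ell)$ along a sequence $a\to0$. Then $\Theta=O(|a|^3)$. The quadratic parts of the components of $\Theta$ vanish simultaneously only on the $a_0$-axis, so $a_i=o(a_0)$ for $i\ge1$. As $M\ne a_0^4$, we get $M=o(|a|^4)$ and then $\Theta=o(|a_0|^3)$. With $\rho=a_1/a_0$, the first group of components gives $a_i=a_0\rho^i+o(a_0^2)$. The last one gives $a_k^2\sim a_0^3$. Hence $a_0\sim\rho^{2k}$ and $a_i\sim\rho^{2k+i}$. Thus $M\sim\rho^{2w}\sim|a|^\ell$, a contradiction that proves \eqref{alg}.

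Now let $N=d=3k+1$, with $m$ close to $m_s$. Write $\sigma=(a,b)\in\RR^{k+1}\times\RR^{2k-1}$, and apply Proposition \ref{real} to
\[
P(a,b)=b\cdot\Theta(a)+M(a),\qquad n\ge\max(\ell+1,\deg P).
\]
Define the continuous map
\[
\Psi(a,b)=b-\frac{|a|\,\Theta(a)}{|\Theta(a)|+|a|^n},\qquad \Psi(0,b)=b .
\]
Where $\Psi=0$ we have $|b|\le|a|$ and $P\ge|a||\Theta|-|a|^{n+1}+M$. So $F(\sigma)\ge c|\sigma|^\ell$ there, by \eqref{alg}. By \eqref{coer}, the map $\Xi(h)=(\Psi(\Sigma h),\Xi_0(h))$ satisfies \eqref{link}, with $\mathcal C=\K\setminus\{0\}$.

Choose $e\in1+\K$ with $\Sigma e=0$. Then $\langle Le,e\rangle<0$ and $\int e\,\rd\mu=\mu(\Omega)$. For $|b|\le r_0$ and $|s|\le r_0^{5/4}$, let
\[
\rho=(r_0-|b|)^{1/(2k)},\qquad \sigma=(a(\rho),b),\qquad g_{(b,s)}=h_\sigma+se .
\]
We have $|\sigma|\asymp r_0$ and $P(\sigma)=\rho^{2w}=(r_0-|b|)^\ell$. By \eqref{taylor},
\[
\E(g_{(b,s)})\le\gamma(r_0-|b|)^\ell+Cr_0^{n+1}-cs^2 .
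\]
This gives the energy bounds of Lemma \ref{shoot}, both in the cell and on its boundary. Finally $\Xi(g_{(b,s)})=(\Psi(\sigma),s\mu(\Omega))$, and $\Psi(\sigma)=b$ when $|b|=r_0$, so the degree is $1$. Lemma \ref{shoot} yields a solution with exponent $\ell$, which proves Theorem \ref{T2}(ii).\qed

\end{document}
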